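\documentclass[11pt]{amsart}
\usepackage{enumerate,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Mod}{Mod}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{Diffeomorphisms of smallest exponential distortion}
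\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the exponential case of a conjecture of Astala, Iwaniec, Martin and Onninen on extremal mappings of finite distortion.
\smallskip

{\it Let $p>0$. If a homeomorphism of the unit circle has an extension $f$ to the disk with $\int e^{pK_f}<\infty$, then exactly one extension minimizes this integral, and it is a real-analytic diffeomorphism.}

\smallskip
The usual variations may make this energy infinite, so a minimizer is not known in advance to satisfy any differential equation. We reach it through free boundary problems, in which only finitely many boundary points are held fixed and the Hopf differential is real on the boundary. The method allows weights and a wide class of integrands. It also shows that local minimizers on arbitrary Riemann surfaces are diffeomorphisms.
\end{abstract}

\maketitle
\tableofcontents

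\section{Introduction}\label{intsec}

We write $\DD$ for the unit disk and $\T$ for its boundary. All homeomorphisms below preserve orientation. A homeomorphism $f$ of class $W^{1,1}_\loc$ has \emph{finite distortion} if $Df=0$ almost everywhere on the zero set of the Jacobian $J_f$. Then $f_{\bar z}=\mu_f f_z$ with $\abs{\mu_f}<1$ a.e., where we set $\mu_f=0$ if $Df=0$. The deviation of $f$ from conformality is measured by either of the functions
\[
H_f=\frac{1+\abs{\mu_f}}{1-\abs{\mu_f}},\qquad
K_f=\frac12\Big(H_f+\frac1{H_f}\Big)=\frac{1+\abs{\mu_f}^2}{1-\abs{\mu_f}^2}.
\]
Astala, Iwaniec, Martin and Onninen~\cite{AIMO}, in the spirit of Ahlfors' proof of Teichm\"uller's theorem~\cite{Ah}, proposed to minimize the mean distortion
\begin{equation}\label{mean}
\int_\DD \Psi(K_f)\,dz
\end{equation}
among homeomorphisms $f\colon\overline\DD\to\overline\DD$ with given boundary values. Here $\Psi$ is convex and increasing. The conjecture that arose from their work asserts that there is a unique minimizer and that it is a diffeomorphism. We follow the formulation of Martin and Yao~\cite[Conjecture~1.1]{MY3}, who single out two cases: the powers $\Psi(t)=t^p$ and the exponentials $\Psi(t)=e^{pt}$. For $\Psi(t)=t$ the minimizer is the inverse of a harmonic mapping~\cite{AIMO}. For other powers and related integrands see~\cite{GT,IMO,MY1,MY3,MY5,Zh}. This paper is about the exponential case, whose difficulty is of a different kind.

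For $\Psi(t)=e^{pt}$ a minimizing homeomorphism is known to exist~\cite{AIMO,MY2}. But composing $f$ with a diffeomorphism $\epsilon$-close to the identity multiplies $K_f$ by $1+O(\epsilon)$, which may make~\eqref{mean} infinite. Formally, such variations say that the inverse $h=f^{-1}$ has a holomorphic \emph{Ahlfors--Hopf differential}
\begin{equation}\label{AH}
\Psi'(K_h)\,h_w\overline{h_{\bar w}}\;dw^2.
\end{equation}
Finite energy does not even guarantee that~\eqref{AH} is locally integrable. Martin and Yao proved that a minimizer is a diffeomorphism \emph{provided} that~\eqref{AH} is holomorphic; see~\cite{MY2} and~\cite[Theorem~3]{MY3}. They verified this hypothesis for mappings between analytically finite Riemann surfaces, where the relevant differentials form a finite-dimensional space~\cite{MY2}. For the disk they left it unverified. The uniqueness theorems of~\cite{MY4,Zh} rely on an integrable differential, and so do not apply either. Our main result requires no such hypothesis.

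\begin{theorem}\label{main}
Let $p>0$. Suppose that a homeomorphism $f_0\colon\T\to\T$ extends to a homeomorphism $f\colon\overline\DD\to\overline\DD$ of finite distortion with $\int_\DD e^{pK_f}<\infty$. Then exactly one such extension minimizes this integral. It is a real-analytic diffeomorphism of $\DD$, and its inverse has a holomorphic Ahlfors--Hopf differential.
\end{theorem}

A mapping that minimizes the energy in a large domain also does so in small disks. Hence the theorem has a local consequence, stated precisely as Theorem~\ref{local}.

\begin{corollary}\label{maincor}
Every homeomorphism between plane domains that locally minimizes $\int e^{pK_f}$ is a real-analytic diffeomorphism.
\end{corollary}

Mappings of exponentially integrable distortion are more often defined in terms of $H_f$. The corresponding integrand is not differentiable at $\mu_f=0$, and this affects the answer.

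\begin{theorem}\label{mainH}
The existence and uniqueness statements of Theorem~\ref{main} hold for the energy $\int_\DD e^{pH_f}$. The minimizer is a diffeomorphism of class $C^{1,\alpha}_\loc$ for some $\alpha=\alpha(p)>0$. It need not be of class $C^2$.
\end{theorem}

In both problems the distortion of the minimizer is controlled pointwise by its energy.

\begin{theorem}\label{meanvalue}
The minimizer of Theorem~\ref{main} satisfies
\[
e^{pK_f(z)}\le \frac{C(p)}{r^2}\int_{B(z,r)}e^{pK_f}\qquad\text{whenever }B(z,r)\subset\DD.
\]
The minimizer of Theorem~\ref{mainH} satisfies the same inequality with $H_f$ in place of $K_f$.
\end{theorem}

The proofs share some features with the work of Iwaniec, Koh, Kovalev and Onninen~\cite{IKKO}, who treated $\Psi(t)=t$ in doubly connected domains. In their problem the boundary values are free. This makes the Hopf differential real on the boundary, so that it is determined by a single constant. A length--area inequality then compares a mapping having such a differential with all competitors, and the problem is solved as one member of a family along which the minimal energy is monotone~\cite[\S\S5--8, 10]{IKKO}. Differentials real on the boundary and a length--area inequality also appear here, in a problem whose boundary is not free at all. We release the boundary values outside a finite set $P\subset\T$, and then let $P$ grow. For the maximal distortion, approximation by such polygons goes back to Reich and Strebel~\cite{RS}.

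The length--area inequality is proved in~\S\ref{rssec}. In~\S\ref{hopsec} we solve the problem for $P$ under the additional constraint $H_f\le M$. There we vary the Beltrami coefficient, as Hamilton did in the classical problem~\cite{Ha}, and the Hopf differential appears as a Lagrange multiplier. The constrained solutions satisfy an elliptic system of the kind that Martin and Yao found for powers~\cite[\S2]{MY1}. In~\S\ref{estsec} we derive from it an interior estimate that involves only the \emph{logarithm} of the Hopf differential. This is the point on which the proof turns, since the energy controls the logarithm although it does not control the differential itself. The constraint is removed in~\S\ref{finsec} and $P$ is exhausted in~\S\ref{exisec}. Uniqueness is inherited from the polygons, so we never need the limiting differential to be integrable. The remaining assertions are proved in~\S\ref{locsec}, and~\S\ref{quesec} contains some questions.

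\section{Statements}\label{stasec}

It is convenient to regard every integrand as a function of $H_f$.

\begin{definition}\label{admissible}
A function $\psi\in C^2[1,\infty)$ with $\psi\ge1$, $\psi'\ge0$ and $\psi''>0$ is \emph{admissible} if
\[
\text{(a)}\ \int_1^\infty\frac{\log\psi(t)}{t^2}\,dt=\infty,\qquad
\text{(b)}\ \liminf_{t\to\infty}\frac{t\psi''(t)}{\psi'(t)}>0,\qquad
\text{(c)}\ \limsup_{t\to\infty}\frac{\log\psi'(t)}{\psi(t)}<\infty.
\]
It is of \emph{smooth type} if $\psi(t)=\Psi\big(\frac12(t+t^{-1})\big)$ with $\Psi\in C^\infty[1,\infty)$ and $\Psi'>0$.
\end{definition}

Condition (a) is the familiar divergence condition from the theory of degenerate Beltrami equations~\cite[Ch.~20]{AIM}. It excludes powers, about which we make no claim. Conditions (b) and (c) only ask $\psi$ to grow regularly. The function $\psi(t)=e^{pt}$ is admissible. The choices $\Psi(t)=e^{pt}$ and $\Psi(t)=\exp e^t$ give admissible functions of smooth type, as does any convex $\Psi\in C^\infty[1,\infty)$ with $\Psi\ge 1$ and $\Psi'>0$ that equals $\exp(pt/\log t)$ for large $t$.

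From now on we fix an admissible $\psi$ and a weight $\eta\in C^\infty(\DD)\cap L^1(\DD)$ with $\eta\ge1$, and put
\[
\E[f]=\int_\DD\psi(H_f)\,\eta\,dz.
\]
We also fix a Jordan domain $\Omega^*$ and a homeomorphism $f_0\colon\T\to\partial\Omega^*$. Let $X\subset\T$ be a closed set with at least three points. We denote by $\F(X)$ the class of homeomorphisms $f\colon\overline\DD\to\overline{\Omega^*}$ that have finite distortion in $\DD$ and agree with $f_0$ on $X$. The \emph{minimum energy function}
\[
\EE(X)=\inf\{\E[f]\colon f\in\F(X)\}
\]
is nondecreasing with respect to inclusion.

\begin{theorem}\label{general}
We have
\begin{equation}\label{supformula}
\EE(X)=\sup\{\EE(P)\colon P\subset X \text{ finite},\ \#P\ge3\}.
\end{equation}
If this quantity is finite, then it is attained by exactly one $f\in\F(X)$. This mapping is a $C^{1,\alpha}_\loc$-diffeomorphism of $\DD$ onto $\Omega^*$, where $\alpha=\alpha(\psi)>0$.

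If $\psi$ is of smooth type, then $f$ is of class $C^\infty$, and for $h=f^{-1}$ the function $\eta(h)\Psi'(K_h)h_w\overline{h_{\bar w}}$ is holomorphic in $\Omega^*$. If moreover $\Psi$ and $\eta$ are real-analytic, so is $f$.
\end{theorem}

Taking $X=\T$ and $\eta\equiv1$ gives Theorem~\ref{main} and the positive part of Theorem~\ref{mainH}. Formula~\eqref{supformula} also characterizes the boundary maps that have an extension of finite energy.

Next, let $R$ and $R^*$ be arbitrary Riemann surfaces, and let $R$ carry a smooth positive area form, by which the energy is defined. A homeomorphism $f\colon R\to R^*$ of finite distortion and locally finite energy is a \emph{local minimizer} if each point of $R$ lies in a coordinate disk $B\Subset R$ with the following property: no homeomorphism of finite distortion that agrees with $f$ outside $B$ has smaller energy in $B$.

\begin{theorem}\label{local}
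Every local minimizer is a diffeomorphism of class $C^{1,\alpha}_\loc$. It is of class $C^\infty$ if $\psi$ is of smooth type, and real-analytic if $\Psi$ and the area form are real-analytic as well.
\end{theorem}

\section{Basic properties of the energy}\label{bassec}

The energy does not change under conformal mappings of the target. We fix three points $\zeta_1,\zeta_2,\zeta_3\in X$ in counterclockwise order. By Carath\'eodory's theorem we may assume, through \S\ref{exisec}, that $\Omega^*$ is the upper half-plane $\HH$ and that $f_0$ takes these points to $0,1,\infty$. The closure $\overline\HH$ is taken in the Riemann sphere, and its boundary is $\widehat\R$. A homeomorphism $\overline\DD\to\overline\HH$ that takes $\zeta_1,\zeta_2,\zeta_3$ to $0,1,\infty$ is called \emph{normalized}. All finite sets $P\subset\T$ considered below contain $\zeta_1,\zeta_2,\zeta_3$.

The first lemma is standard. It is the only place where (a) is used.

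\begin{lemma}\label{compact}
Let $f_i$ be normalized homeomorphisms, locally quasiconformal in $\DD$, with $\E[f_i]\le E$. Then a subsequence converges to a normalized homeomorphism. The mappings and their inverses converge uniformly in the spherical metric.
\end{lemma}

\begin{proof}
In this proof we replace $\HH$ by $\DD$ using a M\"obius transformation. It suffices to show that the mappings and their inverses are equicontinuous. Let $f=f_i$ and $z_\circ\in\overline\DD$. For $0<r<1$ the length of $C_r=\{z\in\DD\colon\abs{z-z_\circ}=r\}$ lies between $r$ and $2\pi r$. Let $\ell(r)$ be the length of $f(C_r)$, and let $\kappa(r)\ge1$ be the mean value of $H_f$ on $C_r$. The operator norm satisfies $\norm{Df}^2=H_fJ_f$. Hence the Cauchy--Schwarz and Jensen inequalities give
\[
\int_0^1\frac{\ell(r)^2}{r\kappa(r)}\,dr\le2\pi^2,\qquad \int_0^1 r\,\psi(\kappa(r))\,dr\le E.
\]
By the second inequality, the set where $\psi(\kappa(r))>r^{-2}$ has $dr/r$-measure at most $E$. So for small $r_\circ$ and $0<\delta<r_\circ$,
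\[
\int_\delta^{r_\circ}\frac{dr}{r\kappa(r)}\ge\int_\delta^{r_\circ}\frac{dr}{r\,\psi^{-1}(r^{-2})}-E.
\]
The substitution $\psi(t)=r^{-2}$ turns the last integral into $\frac12\int t^{-1}\,d\log\psi(t)$. By (a) and integration by parts, it tends to $\infty$ as $\delta\to0$.

Thus, given $\epsilon$ and $r_\circ$, there is $\delta>0$, independent of $i$ and $z_\circ$, such that $\ell(r)<\epsilon$ for some $r\in(\delta,r_\circ)$. The curve $f(C_r)$ cuts off a part of $\DD$ of diameter $O(\epsilon)$. When $\epsilon$ and $r_\circ$ are small, the three-point normalization forces this part to contain $f(\DD\cap B(z_\circ,\delta))$. So the $f_i$ are equicontinuous.

The inverses satisfy $\int\norm{Df^{-1}}^2=\int H_f\le C(\psi)E$. The same argument applies to them, with the weight $\kappa$ omitted; this is the Courant--Lebesgue lemma.
\end{proof}

We now introduce the functions that will express the distortion in terms of the Hopf differential. The function $t\psi'(t)$ has positive derivative and tends to $\infty$. For $G\in\C$ write $G=\abs{G}\sigma$, with $\sigma=1$ if $G=0$. Define $T(G)\ge1$ by
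\[
T\psi'(T)=\abs{G}\ \text{ if }\abs{G}\ge\psi'(1),\qquad T=1\ \text{ if }\abs{G}\le\psi'(1).
\]
For $1<M\le\infty$ put
\[
T_M=\min\{T,M\},\qquad \Theta_M=\psi(T_M),\qquad m_M(G)=\frac{T_M(G)-1}{T_M(G)+1}\,\overline\sigma.
\]
We drop the subscript when $M=\infty$. For $\abs{\nu}<1$ let
\[
\omega(\nu)=\psi\Big(\frac{1+\abs\nu}{1-\abs\nu}\Big),\qquad \Lambda(\nu)=\frac{\abs{1+\nu}^2}{1-\abs\nu^2}\le\frac{1+\abs\nu}{1-\abs\nu}.
\]
The function $\omega$ is convex, and the last inequality is an equality only for $\nu\ge0$.

\begin{lemma}\label{structure}
\begin{enumerate}[(i)]
\item The function $m$ is locally Lipschitz. The functions $\Theta_M$ are $k$-Lipschitz, with $k=k(\psi)<1$.
\item For $1\le t\le M$,
\[
\psi(t)-\Theta_M(G)\ge\frac{\abs G}{T_M(G)}\,\big(t-T_M(G)\big).
\]
\item $\log^+\abs G\le C(\psi)\,\Theta(G)$.
\item The function
\[
\Delta(G,\nu)=\omega(\nu)-\Theta(G)-\abs G\Big(\frac{\Lambda(\sigma\nu)}{T(G)}-1\Big)
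\]
is continuous and nonnegative on $\C\times\DD$. It vanishes only if $\nu=m(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $T$ is locally Lipschitz and $T(0)=1$, so $m$ is locally Lipschitz. Since $\psi''>0$, condition (b) gives $t\psi''\ge c\psi'$ on $[1,\infty)$ for some $c>0$. For $\abs G>\psi'(1)$ we therefore have
\[
\frac{d\Theta}{d\abs G}=\frac{\psi'(T)}{\psi'(T)+T\psi''(T)}\le\frac1{1+c}=:k.
\]

(ii) The number $\lambda=\abs G/T_M$ equals $\psi'(T_M)$ if $1<T_M<M$. It is at most $\psi'(1)$ if $T_M=1$, and at least $\psi'(M)$ if $T_M=M$. Now use the convexity of $\psi$.

(iii) This follows from $\abs G\le T\psi'(T)$ and (c).

(iv) Continuity is clear, also at $G=0$, because of the factor $\abs G$. With $t=(1+\abs\nu)/(1-\abs\nu)$ and $\lambda=\abs G/T$,
\[
\Delta=\big[\psi(t)-\psi(T)-\lambda(t-T)\big]+\lambda\big[t-\Lambda(\sigma\nu)\big].
\]
Both terms are nonnegative. By strict convexity the first vanishes only if $t=T$. If $t=T>1$, then $\lambda>0$, and the second vanishes only if $\sigma\nu\ge0$.
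\end{proof}

\section{A Reich--Strebel-type inequality}\label{rssec}

Let $P^*\subset\widehat\R$ be a finite set that contains $0,1,\infty$. We denote by $\Q(P^*)$ the space of functions
\begin{equation}\label{rational}
\Phi(w)=q(w)\prod_{x\in P^*\setminus\{\infty\}}(w-x)^{-1},
\end{equation}
where $q$ is a real polynomial of degree at most $\#P^*-4$. The differential $\Phi\,dw^2$ is real on $\widehat\R$. Its poles are simple and lie in $P^*$, so it is integrable.

Suppose that $f\colon\DD\to\HH$ is locally quasiconformal and $\Phi$ is holomorphic in $\HH$. We transfer $\Phi$ to the disk by defining $G=\abs G\sigma$ through
\begin{equation}\label{defG}
\eta\,G=2\,(1-\abs{\mu_f}^2)\,\Phi(f)\,f_z^2.
\end{equation}
In particular $\eta\abs G=2\abs{\Phi(f)}J_f$. Hence $G\in L^1_\loc(\DD)$ and $\int_\DD\abs G\eta=2\int_\HH\abs\Phi$.

The next proposition is the main inequality of Reich and Strebel~\cite{RS} for polygons. We include its proof because our competitors need not be quasiconformal. It plays the role that the Reich--Walczak inequalities play in~\cite[\S5]{IKKO}.

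\begin{proposition}\label{RS}
Let $f$ be a normalized homeomorphism, locally quasiconformal in $\DD$. Let $\Phi\in\Q(f(P))$, and assume that $G\mu_f\ge0$ a.e. Let $g\colon\overline\DD\to\overline\HH$ be a homeomorphism of finite distortion with $g=f$ on $P$. Suppose that either
\begin{enumerate}[(1)]
\item $f$ and $g$ are quasiconformal, or
\item $f$ is a $C^1$-diffeomorphism in $\DD$.
\end{enumerate}
Then
\begin{equation}\label{RSineq}
\int_\DD\frac{\Lambda(\sigma\mu_g)}{H_f}\,\abs G\,\eta\ \ge\ \int_\DD\abs G\,\eta.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\Phi\not\equiv0$. The homeomorphism $\xi=g\circ f^{-1}$ of $\overline\HH$ fixes the points of $P^*=f(P)$. In both cases $\xi\in W^{1,1}_\loc(\HH)$ and the chain rule is valid. Extend $\xi$ to the sphere by reflection. Since it maps each arc of $\widehat\R\setminus P^*$ onto itself, the extension is homotopic to the identity in $\widehat\C\setminus P^*$.

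We use three classical facts about horizontal trajectories~\cite[\S\S11, 14, 17]{St}.
\begin{itemize}
\item For an integrable meromorphic differential on the sphere, each trajectory ray is closed, is recurrent, or tends to a zero or a pole.
\item A holomorphic differential on a simply connected domain has neither closed trajectories nor recurrent rays.
\item A closed trajectory of a holomorphic differential $\Phi\,dw^2$ on a Riemann surface minimizes the length $\int\abs\Phi^{1/2}\abs{dw}$ in its free homotopy class.
\end{itemize}
Discard the finitely many trajectories that tend to a zero or a pole, or meet $P^*$. By the first two facts, every other trajectory through a point of $\HH$ reaches $\widehat\R$ in both directions. It does so at right angles, because $\Phi$ is real there. By symmetry it is closed, and consists of a crosscut $\gamma$ of $\HH$ and its mirror image. The third fact, applied in $\widehat\C\setminus P^*$, yields
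\[
\int_{\xi(\gamma)}\abs\Phi^{1/2}\abs{dw}\ge\int_\gamma\abs\Phi^{1/2}\abs{dw}.
\]
The mapping $\xi$ is locally absolutely continuous on almost every $\gamma$. Let $\partial_\tau$ denote the derivative along the unit tangent of $\gamma$. Integrating with respect to the transverse measure, we get
\begin{equation}\label{length}
\int_\HH\abs{\Phi(\xi)}^{1/2}\,\abs{\partial_\tau\xi}\,\abs\Phi^{1/2}\ge\int_\HH\abs\Phi.
\end{equation}

Let $e=e(z)$ be a unit vector with $\sigma e^2=1$. For almost every $z$,
\begin{equation}\label{direction}
\abs{\partial_e g}^2=\abs{g_z}^2\abs{1+\sigma\mu_g}^2=\Lambda(\sigma\mu_g)\,J_g.
\end{equation}
This holds also where $Dg=0$. Since $\sigma\mu_f=\abs{\mu_f}$, we have $\partial_ef=(1+\abs{\mu_f})f_z\,e$. Hence $\abs{\partial_ef}^2=H_fJ_f$, and $\Phi(f)(\partial_ef)^2>0$ by~\eqref{defG}. So $\partial_ef$ is tangent to the trajectory, and the chain rule gives
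\[
\abs{\partial_\tau\xi}^2=NJ_\xi,\qquad\text{where }\ N\circ f=\frac{\Lambda(\sigma\mu_g)}{H_f}.
\]
As $\xi$ is a Sobolev homeomorphism, $\int\abs{\Phi(\xi)}J_\xi\le\int\abs\Phi$. The Cauchy--Schwarz inequality now turns~\eqref{length} into $\int N\abs\Phi\ge\int\abs\Phi$. The substitution $w=f(z)$ gives~\eqref{RSineq}.
\end{proof}

\section{Hopf differentials}\label{hopsec}

\begin{definition}\label{statdef}
Let $1<M\le\infty$. A normalized homeomorphism $f$, locally quasiconformal in $\DD$, is \emph{$M$-stationary} if there is a holomorphic function $\Phi$ in $\HH$ for which the function $G$ in~\eqref{defG} satisfies
\begin{align}
\mu_f&=m_M(G)&&\text{a.e. in }\DD,\label{stat1}\\
(\eta G)_{\bar z}&=\eta\,\partial_z\big[\Theta_M(G)\big]&&\text{in the sense of distributions.}\label{stat2}
\end{align}
When $M=\infty$ we say that $f$ is \emph{stationary}.
\end{definition}

Note that~\eqref{stat1} implies $G\mu_f\ge0$, $H_f=T_M(G)$ and $\psi(H_f)=\Theta_M(G)$. For $M=\infty$ and $\psi$ of smooth type,~\eqref{stat2} is the inner variational equation of~\cite{AIMO}; see also~\cite[(1.3)]{MY3}.

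\begin{proposition}\label{truncated}
Let $P\subset\T$ be finite. For all large $M$ there is an $M$-stationary quasiconformal mapping $f_M$ with $\Phi_M\in\Q(f_M(P))$. As $M\to\infty$, we have $f_M\to f_0$ on $P$, and both $\E[f_M]$ and $\int_\DD\abs{G_M}\eta$ remain bounded.
\end{proposition}

\begin{proof}
\emph{Step 1: a penalized problem.} Write $P=\{\zeta_1,\dots,\zeta_n\}$ and $x_j=f_0(\zeta_j)$. We minimize
\begin{equation}\label{penal}
\E[f]+M\sum_{j=4}^n\big(f(\zeta_j)-x_j\big)^2
\end{equation}
among normalized quasiconformal mappings with $H_f\le M$. This class is compact under uniform convergence. Along a convergent sequence in it, the differentials and the Jacobians converge weakly in $L^1_\loc$. The function $(A,J)\mapsto\psi(\max\{1,\norm A^2/J\})$ is convex for $J>0$, so $\E$ is lower semicontinuous. Hence a minimizer $f=f_M$ exists.

Any boundary values on $P$ that are normalized and correctly ordered can be realized by a quasiconformal mapping. It suffices to compose a M\"obius transformation with $x+iy\mapsto l(x)+iy$, where $l$ is increasing and piecewise linear. Let $g_*$ be such a mapping with $g_*=f_0$ on $P$. For $M\ge\sup H_{g_*}$ the minimum of~\eqref{penal} is at most $\E[g_*]$. Thus $\E[f_M]$ is bounded and $f_M(\zeta_j)\to x_j$.

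\emph{Step 2: variation of the Beltrami coefficient.} Put $\mu=\mu_f$, $y_j=f(\zeta_j)$ and $\rho=(M-1)/(M+1)$. Let $\nu$ be measurable with $\abs\nu\le\rho$. For $0\le s\le1$ let $f^s$ be the normalized quasiconformal mapping with coefficient $\mu+s(\nu-\mu)$. The coefficient of $f^s\circ f^{-1}$ equals $s\beta+O(s^2)$ in $L^\infty$, where
\[
\beta\circ f=\frac{\nu-\mu}{1-\abs\mu^2}\,\frac{f_z}{\overline{f_z}}.
\]
By the Ahlfors--Bers variational formula~\cite[Ch.~V]{Ahb},
\[
f^s(\zeta_j)=y_j-\frac{2s}\pi\re\int_\HH\beta(w)\,\frac{y_j(y_j-1)}{w(w-1)(w-y_j)}\,dw+o(s),
\]
where $dw$ is the area element. Define $\Phi\in\Q(f(P))$ by
\[
\Phi(w)=\frac M\pi\sum_{j=4}^n(y_j-x_j)\,\frac{y_j(y_j-1)}{w(w-1)(w-y_j)},
\]
and define $G$ by~\eqref{defG}. The derivative of the second term in~\eqref{penal} at $s=0$ is
\[
-4\re\int_\HH\beta\,\Phi=-4\re\int_\DD(\nu-\mu)\,\Phi(f)f_z^2=-2\re\int_\DD\frac{G\,(\nu-\mu)}{1-\abs\mu^2}\,\eta.
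\]
Since $\omega$ is convex, $\E[f^s]\le\E[f]+s\int(\omega(\nu)-\omega(\mu))\eta$. The minimality of $f$ therefore gives
\[
\int_\DD\Big[\omega(\nu)-\omega(\mu)-\frac{2\re\big(G\,(\nu-\mu)\big)}{1-\abs\mu^2}\Big]\eta\ge0.
\]
We may take $\nu$ constant on any measurable set and equal to $\mu$ elsewhere. So for almost every $z$, the number $\mu(z)$ minimizes
\[
\nu\mapsto\omega(\nu)-\frac{2\re(G(z)\nu)}{1-\abs{\mu(z)}^2}\qquad\text{over }\abs\nu\le\rho.
\]
In particular $G\mu\ge0$. The radial derivative of $\omega$ at $\mu$ is $2H_f\psi'(H_f)/(1-\abs\mu^2)$. Consequently $\abs G=H_f\psi'(H_f)$ where $1<H_f<M$, while $\abs G\le\psi'(1)$ where $H_f=1$, and $\abs G\ge M\psi'(M)$ where $H_f=M$. This is~\eqref{stat1}.

\emph{Step 3: inner variation.} Let $\varphi\in C_0^\infty(\DD)$ and $\phi_s(z)=z+s\varphi(z)$, where $s$ is small and real. The mapping $g=f\circ\phi_s$ may violate the constraint $H_g\le M$, but Proposition~\ref{RS} applies to it regardless. By~\eqref{direction} and the chain rule,
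\[
\Lambda(\sigma\mu_g)\le(H_f\circ\phi_s)\,\frac{\abs{\partial_e\phi_s}^2}{J_{\phi_s}}
=(H_f\circ\phi_s)\big(1+2s\re(\sigma\varphi_{\bar z})+O(s^2)\big).
\]
Insert this into~\eqref{RSineq}, and apply Lemma~\ref{structure}(ii) with $t=H_f\circ\phi_s\le M$. We obtain
\[
0\le\int_\DD\big[\psi(H_f)\circ\phi_s-\psi(H_f)\big]\eta+2s\re\int_\DD\frac{H_f\circ\phi_s}{H_f}\,G\,\varphi_{\bar z}\,\eta+O(s^2).
\]
After a change of variables, the first integral equals $-2s\re\int\psi(H_f)(\eta\varphi)_z+O(s^2)$. In the second integral the quotient is bounded and tends to $1$ in measure as $s\to0$, and $G\eta\in L^1$. Divide by $s$ and let $s\to0$ from both sides. Doing the same with $i\varphi$, we find
\[
\int_\DD\eta\,G\,\varphi_{\bar z}=\int_\DD\psi(H_f)\,(\eta\varphi)_z.
\]
This is~\eqref{stat2}.

\emph{Step 4: the bound for $G$.} The points $f_M(\zeta_j)$ converge to distinct limits. So the construction in Step~1 provides quasiconformal mappings $g_M$ with $g_M=f_M$ on $P$ and $H_{g_M}\le L$, where $L$ does not depend on $M$. By Proposition~\ref{RS},
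\[
\int_\DD\Big(1-\frac L{H_f}\Big)\abs G\,\eta\le0.
\]
Let $M>2L$. Where $H_f\ge2L$, the first factor is at least $1/2$. Where $H_f<2L$, it is at least $-L$, and $\abs G\le2L\psi'(2L)$. Hence $\int\abs G\eta\le(2L+1)\,2L\psi'(2L)\norm\eta_{L^1}$.
\end{proof}

\section{Interior estimates}\label{estsec}

We recall two properties of a quasiregular mapping $F$ with $\abs{F_{\bar z}}\le k\abs{F_z}$ in a disk $B$. First, if $\vartheta\ge0$ is convex, nondecreasing, and constant near $-\infty$, then
\begin{equation}\label{moser}
\sup_{\frac12B}\vartheta(\log\abs F)\le\frac{C(k)}{\abs B}\int_B\vartheta(\log\abs F).
\end{equation}
Indeed, $\vartheta(\log\abs F)$ is a subsolution of a uniformly elliptic equation in divergence form, to which Moser's local maximum principle applies~\cite[Ch.~3 and~14]{HKM}. Second, $F$ satisfies interior H\"older estimates in terms of $\sup\abs F$, with an exponent that depends only on $k$~\cite[Ch.~3 and~5]{AIM}.

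\begin{lemma}\label{estimate}
Let $f$ be $M$-stationary, $1<M\le\infty$. Then $G\in W^{1,2}_\loc(\DD)$ and
\begin{equation}\label{qr}
\abs{G_{\bar z}}\le k\abs{G_z}+2\abs b\,\abs G,\qquad\text{where } b=\eta_{\bar z}/\eta.
\end{equation}
There is $\alpha=\alpha(k)>0$ such that, for every disk $Y\Subset\DD$, the norm $\norm G_{C^\alpha(Y)}$ is bounded in terms of $k$, $\eta$, $Y$ and $\int_\DD\log^+\abs G$ alone.
\end{lemma}

\begin{proof}
The function $u=\Theta_M(G)=\psi(H_f)$ is locally bounded, and~\eqref{stat2} reads $G_{\bar z}+bG=u_z$. For $\chi\in C_0^\infty(\DD)$ we get
\[
(\chi G)_{\bar z}=(\chi u)_z+v,\qquad v=(\chi_{\bar z}-b\chi)G-\chi_zu.
\]
Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms. By Liouville's theorem,
\begin{equation}\label{repr}
\chi G=\mathcal S(\chi u)+\mathcal Cv.
\end{equation}
The first term on the right is in $L^2$. Since $v\in L^1$, the second is in $L^{3/2}_\loc$. As $\chi$ is arbitrary, $G\in L^{3/2}_\loc$. Repeating the argument, we get $G\in L^2_\loc$ and $v\in L^2$.

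Write $d_aU=U(\cdot+a)-U$. The operator $\mathcal S$ is an isometry of $L^2$ that commutes with translations, and $\nabla\mathcal Cv\in L^2$. Moreover $\abs{d_au}\le k\abs{d_aG}$ by Lemma~\ref{structure}(i). For small $a$ it follows from~\eqref{repr} that
\[
\norm{d_a(\chi G)}_2\le\norm{d_a(\chi u)}_2+C\abs a\le k\norm{d_a(\chi G)}_2+C'\abs a.
\]
Since $k<1$, we conclude that $G\in W^{1,2}_\loc$. The function $u$ is real, so $\abs{u_z}=\frac12\abs{\nabla u}\le\frac k2(\abs{G_z}+\abs{G_{\bar z}})$. Together with the equation this gives~\eqref{qr}.

We now apply the similarity principle of Bers and Nirenberg~\cite{BN}. In a disk $B\Subset\DD$ write $G_{\bar z}=qG_z+cG$ with $\abs q\le k$ and $\abs c\le2\abs b$. Extend $q$ and $c$ by zero. The operator $I-q\mathcal S$ is invertible on $L^r$ for some $r=r(k)>2$. The function $S=\mathcal C(I-q\mathcal S)^{-1}c$ solves $S_{\bar z}=qS_z+c$, and its norm in $C^{1-2/r}(B)$ is bounded in terms of $k$ and $\sup_B\abs b$. Then $F=e^{-S}G$ belongs to $W^{1,2}(B)$ and satisfies $F_{\bar z}=qF_z$. Thus $F$ is quasiregular.

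Inequality~\eqref{moser} with $\vartheta(x)=\max\{x,0\}$ bounds $F$ on $\frac12B$ in terms of $\int_B\log^+\abs G$. The H\"older estimates for $F$ and $S$ then give one for $G$ on $\frac14B$. Cover $Y$ by finitely many such disks.
\end{proof}

\begin{proposition}\label{limit}
Let $f_i$ be $M_i$-stationary, where $M_i\to\infty$ and the value $M_i=\infty$ is allowed. Suppose that
\[
\sup_i\Big(\E[f_i]+\int_\DD\log^+\abs{G_i}\Big)<\infty.
\]
Then a subsequence converges, uniformly on $\overline\DD$ and in $C^1_\loc(\DD)$, to a stationary mapping $f$. The limit is a $C^{1,\alpha}_\loc$-diffeomorphism in $\DD$. Along this subsequence $G_i\to G$ and $\Phi_i\to\Phi$ locally uniformly, and $\E[f]\le\liminf\E[f_i]$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{compact} and~\ref{estimate} we may assume that $f_i$ converges uniformly to a normalized homeomorphism $f$, and that $G_i$ is bounded in $C^\alpha_\loc$ and converges locally uniformly to a function $G$. On any compact set, $T(G_i)<M_i$ for large $i$. There $\mu_{f_i}=m(G_i)$, so these coefficients are bounded in $C^\alpha$ and their moduli stay away from $1$.

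Solutions of a Beltrami equation with such a coefficient satisfy interior $C^{1,\alpha}$ estimates, and homeomorphic solutions have positive Jacobian~\cite[Ch.~15]{AIM}. Hence $f_i\to f$ in $C^1_\loc$, $\mu_f=m(G)$, and $f$ is a $C^{1,\alpha}_\loc$-diffeomorphism. In particular $f_z\ne0$. Equation~\eqref{defG} now shows that $\Phi_i$ converges locally uniformly to a holomorphic function $\Phi$, and that~\eqref{defG} holds for the limits. Equation~\eqref{stat2} also passes to the limit. The inequality for the energies follows from Fatou's lemma.
\end{proof}

\section{The minimum energy function on finite sets}\label{finsec}

We can now solve the free boundary problem. Inequality~\eqref{gap} below is the counterpart of~\cite[Proposition~10.2]{IKKO}.

\begin{proposition}\label{polygon}
Let $P\subset\T$ be finite. There is a stationary diffeomorphism $f_P\in\F(P)$ of finite energy with $\Phi_P\in\Q(f_0(P))$. For every $g\in\F(P)$,
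\begin{equation}\label{gap}
\E[g]\ge\E[f_P]+\int_\DD\Delta(G_P,\mu_g)\,\eta.
\end{equation}
In particular, $\E[f_P]=\EE(P)$.
\end{proposition}

\begin{proof}
Since $\log^+\abs G\le\abs G\eta$, the mappings $f_M$ of Proposition~\ref{truncated} satisfy the hypotheses of Proposition~\ref{limit}. Let $f=f_P$ be the limit of a subsequence. It has finite energy and agrees with $f_0$ on $P$. The functions $\Phi_M$ converge locally uniformly in $\HH$, and the points of $f_M(P)$ converge too. So the numerators in~\eqref{rational}, which are real polynomials of bounded degree, converge. Hence $\Phi_P\in\Q(f_0(P))$, and $G=G_P$ satisfies $G\eta\in L^1$.

By the definition of $\Delta$,
\[
\psi(H_g)=\psi(H_f)+\Delta(G,\mu_g)+\abs G\Big(\frac{\Lambda(\sigma\mu_g)}{H_f}-1\Big)\qquad\text{a.e.}
\]
Multiply by $\eta$ and integrate. The last term is bounded below by an integrable function, and its integral is nonnegative by case (2) of Proposition~\ref{RS}.
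\end{proof}

The bound for $\int\abs{G_P}\e{}ta$ obtained in \S\ref{hopsec} depends on $P$, and we cannot expect it to be uniform. Lemma~\ref{structure}(iii) supplies a weaker bound that is uniform:
\begin{equation}\label{logbound}
\int_\DD\log^+\abs{G_P}\le C(\psi)\int_\DD\psi(H_{f_P})\le C(\psi)\,\EE(P).
\end{equation}
This is exactly what Proposition~\ref{limit} requires. It holds only after the constraint has been removed, which is why we let $M\to\infty$ before enlarging $P$.

\section{Existence and uniqueness: Theorem~\ref{general}}\label{exisec}

\begin{proof}[Proof of Theorem~\ref{general}]
Let $E$ be the supremum in~\eqref{supformula}. Clearly $E\le\EE(X)$, so we may assume that $E<\infty$. Choose finite sets $P_1\subset P_2\subset\dots\subset X$ whose union is dense in $X$. Let $f_n=f_{P_n}$ and $G_n=G_{P_n}$.

We have $\E[f_n]=\EE(P_n)\le E$. By~\eqref{logbound} and Proposition~\ref{limit}, a subsequence converges to a stationary $C^{1,\alpha}_\loc$-diffeomorphism $f$ with $\E[f]\le E$. The convergence is uniform on $\overline\DD$, so $f=f_0$ on every $P_n$, and hence on $X$. Thus $f\in\F(X)$ and $\EE(X)\le\E[f]\le E$. This proves~\eqref{supformula} and shows that $f$ is a minimizer.

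Let $g\in\F(X)$. Then $g\in\F(P_n)$ for every $n$, so~\eqref{gap} applies. Along the subsequence $G_n\to G$ pointwise, and $\Delta$ is continuous and nonnegative. Fatou's lemma yields
\[
\E[g]\ge\E[f]+\int_\DD\Delta(G,\mu_g)\,\eta.
\]
If $g$ is also a minimizer, then Lemma~\ref{structure}(iv) gives $\mu_g=m(G)=\mu_f$ a.e. The homeomorphism $g\circ f^{-1}\in W^{1,1}_\loc(\HH)$ then satisfies the Cauchy--Riemann equation, so it is conformal by Weyl's lemma. It fixes $0,1,\infty$. Therefore $g=f$.

Suppose now that $\psi$ is of smooth type. Then $\psi'(1)=0$, and $m$ is the inverse of the mapping
\begin{equation}\label{Gamma}
\mu\mapsto\frac{2\,\Psi'(K)\,\bar\mu}{1-\abs\mu^2},\qquad K=\frac{1+\abs\mu^2}{1-\abs\mu^2}.
\end{equation}
This mapping is a $C^\infty$-diffeomorphism of $\DD$ onto $\C$. Indeed, its modulus $t\psi'(t)$ has positive derivative in $t=(1+\abs\mu)/(1-\abs\mu)$, and its differential at the origin is $2\Psi'(1)\,d\bar\mu$. Hence $m$ and $\Theta$ are smooth. Equation~\eqref{stat2} takes the form
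\[
G_{\bar z}-\Theta_G(G)\,G_z-\Theta_{\bar G}(G)\,\overline{G_{\bar z}}=-bG,\qquad\abs{\Theta_G}+\abs{\Theta_{\bar G}}\le k<1.
\]
This is an elliptic system, and $G\in C^\alpha_\loc\cap W^{1,2}_\loc$. Repeated use of the Schauder estimates~\cite[Ch.~15]{AIM} shows that $G$ is smooth. Then $\mu_f=m(G)$ is smooth, and so is $f$. If $\Psi$ and $\eta$ are real-analytic, then Morrey's analyticity theorem for elliptic systems~\cite{Mo} applies first to $G$ and then to $f$.

Finally, the inverse $h=f^{-1}$ has derivatives $h_w=\overline{f_z}/J_f$ and $h_{\bar w}=-f_{\bar z}/J_f$ at $w=f(z)$. By~\eqref{Gamma} and~\eqref{defG},
\[
\eta(h)\,\Psi'(K_h)\,h_w\overline{h_{\bar w}}=-\frac{\eta\,\Psi'(K_f)\,\overline{\mu_f}}{(1-\abs{\mu_f}^2)^2f_z^2}=-\Phi(w),
\]
which is holomorphic. All these conclusions are preserved when the target $\HH$ is mapped conformally back onto the original domain $\Omega^*$.
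\end{proof}

\section{Local minimizers and pointwise bounds}\label{locsec}

\begin{proof}[Proof of Theorem~\ref{local}]
The minimizing property of a disk $B$ passes to smaller disks. So we may assume that $f(\overline B)$ lies in a coordinate chart, that $B=\DD$, and, after multiplying the area form by a constant, that $\eta\ge1$. Then $\Omega^*=f(\DD)$ is a Jordan domain. Take $f_0=f|_\T$.

If $g\in\F(\T)$ has finite energy, then $\norm{Dg}=(H_gJ_g)^{1/2}$ is integrable in $\DD$. The homeomorphism that equals $g$ in $\DD$ and $f$ elsewhere is therefore of class $W^{1,1}_\loc$, and it has finite distortion. Hence $\E[f]\le\E[g]$. So $f|_{\overline\DD}$ is the unique minimizer of Theorem~\ref{general}, and it has the stated regularity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{meanvalue}]
Here $\eta\equiv1$, so $b=0$, and $G$ is quasiregular by~\eqref{qr}. Let $\vartheta(x)=e^x/x$ for $x\ge1$ and $\vartheta(x)=e$ for $x\le1$. This function is convex and nondecreasing. For both integrands under consideration, $t\psi'(t)$ is comparable to $t\psi(t)$ for large $t$, and its logarithm is comparable to $t$. Hence $\vartheta(\log\abs G)$ is comparable to $\Theta(G)=\psi(H_f)$, with constants that depend only on $p$. Apply~\eqref{moser} with $F=G$.
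\end{proof}

The following example completes the proof of Theorem~\ref{mainH}. Radial extremals of this kind were studied by Martin and McKubre-Jordens~\cite{MM}.

\begin{example}\label{example}
Let $A=\{1/2<\abs z<2\}$ and
\[
f(z)=z\exp\Big(-\frac1p\Big(\log^+\frac1{\abs z}\Big)^2\Big).
\]
Then $f$ minimizes $\int_Ae^{pH_g}$ among all homeomorphisms $g\colon A\to f(A)$ of finite distortion. It is conformal in $\{1<\abs z<2\}$, and it is not of class $C^2$ at any point of $\T$.
\end{example}

\begin{proof}
The last two assertions are evident. A computation gives $H_f=1+\frac2p\log^+\frac1{\abs z}$, and therefore
\[
\int_A H_f\,\frac{dz}{\abs z^2}=2\pi\Mod f(A).
\]
Here $\Mod$ is the logarithm of the ratio of the radii. The function $\lambda=pe^p/\abs z^2$ equals $pe^{pH_f}$ where $\abs z\le1$. It is at most $pe^p$ where $\abs z\ge1$, and there $H_f=1$. By convexity,
\[
e^{pH_g}-e^{pH_f}\ge\lambda\,(H_g-H_f).
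\]
The Reich--Walczak inequality~\cite[Proposition~5.1(b)]{IKKO} states that $\int_A\abs{\partial_rg}^2J_g^{-1}\abs z^{-2}\ge2\pi\Mod g(A)$ for every homeomorphism of class $W^{1,1}_\loc$ onto a bounded ring domain, the quotient being $0$ where $\partial_r g=0$. As $\abs{\partial_rg}^2\le H_gJ_g$, we get $\int_A\lambda\,(H_g-H_f)\ge0$.
\end{proof}

Restrict $f$ to a small disk centered on $\T$, rescale that disk to $\DD$, and map the image conformally onto $\DD$. As in the proof of Theorem~\ref{local}, the result is the minimizer for its own boundary values. It is not of class $C^2$.

\section{Open questions}\label{quesec}

The differential $\Phi$ of the minimizer in Theorem~\ref{main} is integrable exactly when $K_fe^{pK_f}$ is. Our proof does not need this, but it leaves open whether the differential equation characterizes the minimizer.

\begin{question}
Let $f\colon\overline\DD\to\overline\DD$ be a homeomorphism with $\int e^{pK_f}<\infty$. Suppose that $f$ is a diffeomorphism in $\DD$ and that the Ahlfors--Hopf differential of its inverse is holomorphic. Must $f$ be the minimizer for its boundary values?
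\end{question}

Theorem~\ref{meanvalue} gives $K_f(z)\le\frac2p\log\frac1{1-\abs z}+O(1)$ for all boundary data of finite energy. One expects more for smooth data.

\begin{question}
If $f_0$ is a smooth diffeomorphism of $\T$, is the minimizer quasiconformal?
\end{question}

The hyperbolic area density is not integrable, so Theorem~\ref{general} does not cover it, although Theorem~\ref{local} does. An affirmative answer to our last question would be an exponential analogue of Markovic's solution of the Schoen conjecture~\cite{Ma}.

\begin{question}
Does every quasisymmetric homeomorphism of $\T$ have a unique quasiconformal extension that locally minimizes $\int e^{pK_f}(1-\abs z^2)^{-2}\,dz$?
\end{question}

\end{document}
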